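\documentclass[12pt]{amsart}
\usepackage{amssymb,amsfonts,mathrsfs}
\let\mathcal\mathscr
\def\cE{\mathcal{E}}\def\cF{\mathcal{F}}\def\cG{\mathcal{G}}
\def\cH{\mathcal{H}}\def\cI{\mathcal{I}}\def\cJ{\mathcal{J}}
\def\cK{\mathcal{K}}\def\cL{\mathcal{L}}\def\cN{\mathcal{N}}
\def\cO{\mathcal{O}}\def\cP{\mathcal{P}}\def\cR{\mathcal{R}}
\def\cX{\mathcal{X}}\def\cC{\mathcal{C}}
\def\fa{\mathfrak a}\def\fb{\mathfrak b}\def\fc{\mathfrak c}
\def\fd{\mathfrak d}\def\fq{\mathfrak q}
\def\IT{\mathrm{IT}^0}
\newcommand{\tw}[1]{\langle #1\rangle}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\mult}{mult}

\newtheorem{lemm}{Lemma}[section]
\newtheorem{theo}[lemm]{Theorem}
\newtheorem{coro}[lemm]{Corollary}
\newtheorem{prop}[lemm]{Proposition}
\theoremstyle{definition}
\newtheorem{rema}[lemm]{Remark}
\newtheorem{conj}[lemm]{Conjecture}
\numberwithin{equation}{section}

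\begin{document}
\title[A numerical criterion for syzygies]{A nearly optimal numerical criterion for syzygies of abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $(A,L)$ be a complex polarized abelian variety of dimension $g$. One says that $L$ satisfies property $(N_p)$ if it embeds $A$ as a projectively normal variety whose minimal free resolution is linear for $p$ steps. By a theorem of Pareschi \cite{P}, this holds when $L$ is an $m$-th power with $m\geq p+3$. For arbitrary polarizations, and in particular for primitive ones, one looks for a criterion in terms of the degrees of abelian subvarieties. Ito \cite{I1} and Lozovanu \cite{Loz} proposed the following.

\begin{conj}\label{IL}
If $(L^d\cdot B)>(d(p+2))^d$ for every abelian subvariety $B\subset A$ of dimension $d\geq1$, then $L$ satisfies $(N_p)$.
\end{conj}

Jiang \cite{J} obtained this conclusion in every dimension under the hypothesis
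$$(L^d\cdot B)>(2d(p+2))^d.$$
He shows that the basepoint-freeness threshold of \cite{JP} then satisfies $\beta(L)<\frac1{p+2}$, which implies $(N_p)$ by Caucci's criterion \cite{C}. This method has a limit. Since $\beta(L)\geq h^0(L|_B)^{-1/d}$ (see \cite{I2}), it can only apply when $h^0(L|_B)>(p+2)^d$.

We show that for large $p$ much less is needed, and we determine the correct bound up to a small additive constant.

\begin{theo}\label{main}
For every $g$ there is an integer $p_0(g)$ with the following property. Let $(A,L)$ be a polarized abelian variety of dimension $g$ and let $p\geq p_0(g)$. If
\begin{equation}\label{hyp}
h^0(B,L|_B)\geq\Big(3+\frac{p}{\dim B}\Big)^{\dim B}
\end{equation}
for every non-zero abelian subvariety $B\subset A$, then $L$ satisfies $(N_p)$.
\end{theo}

The integer $p_0(g)$ depends neither on $A$ nor on the type of $L$. In terms of intersection numbers, \eqref{hyp} reads
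$$(L^d\cdot B)\geq\frac{d!}{d^d}\,(p+3d)^d .$$
Thus the leading coefficient, which is $(2d)^d$ in Jiang's theorem and $d^d$ in Conjecture \ref{IL}, becomes $d!/d^d$. This value is optimal for every $d$. In fact the theorem becomes false if $3$ is replaced by $2$ for any one value of $\dim B$, because of Jacobians (Subsection \ref{sharp}).

\begin{coro}\label{cor}
Let $(A,L)$ be a polarized abelian variety of dimension $g$. Let $B$ run over its non-zero abelian subvarieties and write $d=\dim B$.
\begin{itemize}
\item[(1)] There is a constant $c_g$ such that, for every $p\geq0$, the inequalities $h^0(L|_B)\geq(c_g+p/d)^d$ imply $(N_p)$.
\item[(2)] For $p$ large in terms of $g$, the inequalities $(L^d\cdot B)>(p+2)^d$ imply $(N_p)$.
\item[(3)] Let $p\geq p_0(g)$ and assume \eqref{hyp} for $d\geq2$. Then $L$ satisfies $(N_p)$ if and only if $A$ contains no elliptic curve of degree at most $p+2$.
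\end{itemize}
\end{coro}

\begin{rema}
Let us compare these statements with earlier work.

For surfaces, K\"uronya and Lozovanu \cite{KL} proved the equivalence in (3) when $(L^2)\geq5(p+2)^2$. Ito \cite{I1,I2} proved Conjecture \ref{IL} for $g\leq3$. For large $p$, his bounds $4(p+2)^2$ and $27(p+2)^3$ are replaced here by $\frac12(p+6)^2$ and $\frac29(p+9)^3$.

In any dimension, Lazarsfeld, Pareschi and Popa \cite{LPP} deduce $(N_p)$ from the bound $\varepsilon(L)>g(p+2)$ on the Seshadri constant. Ito \cite{I3} treats general polarizations of type $(1,\dots,1,\delta)$ by means of $\beta(L)$.

These results hold for all $p$. We do not compute $p_0(g)$, and we prove nothing new for small $p$. We also leave open whether the strict inequalities $h^0(L|_B)>(2+p/d)^d$ suffice for large $p$.
\end{rema}

Let $M$ be the kernel of $H^0(L)\otimes\cO_A\to L$. The arguments of \cite{P,LPP,C} control the tensor powers of $M$, whereas ours uses the exterior powers in an essential way. The difference is related to the one between jet ampleness and $p$-very ampleness in \cite{ELY,Ag}. The proof has three steps.
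\begin{itemize}
\item An alternating function of many variables vanishes to high order along the diagonals. With Skoda's division theorem, this reduces the problem to interpolation at a bounded number of \emph{distinct} points.
\item If these points do not gather on a curve of small degree, an interpolation determinant solves the problem.
\item If they do, the curve is an Abel--Jacobi curve, and we apply Kodaira vanishing on the family of its translates.
\end{itemize}
Computing Koszul cohomology on products goes back to Green, and products of Koszul cycles were used for Veronese embeddings in \cite{BCR}. The division lemmas are those of Ein and Lazarsfeld \cite{EL2}. Jiang's theorem provides the initial estimates.

\section{General results}

\subsection{Twisted sheaves and vanishing}\label{facts}
A \emph{class} is a rational numerical divisor class, and $N\leq N'$ means that $N'-N$ is nef. Square brackets denote pull-backs. For instance, $N[x-y]$ and $\cF[x-y]$ are the pull-backs of $N$ and $\cF$ under $(x,y)\mapsto x-y$. On an abelian variety $X$ we view classes as Hermitian forms on $T_oX$, and we put $\chi(N)=(N^{\dim X})/(\dim X)!$. For $N$ nef and $\epsilon>0$ we have
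\begin{equation}\label{CS}
N[x\pm y]\leq(1+\epsilon)N[x]+(1+\epsilon^{-1})N[y].
\end{equation}

A vector bundle on $X$ has \emph{slope $N$} if its pull-back under some isogeny $\pi$ is a direct sum of line bundles of class $\pi^*N$. The direct image under $\pi$ of a line bundle of class $\pi^*N$ is an example. Let $\cF$ be a coherent sheaf. We say that $\cF\tw N$ is $\IT$ if $\cF\otimes\cE$ has no higher cohomology for every $\cE$ of slope $N$. This is the notion of \cite{JP}. We say that $\cF\tw N$ is \emph{generated} if $\cF$ is a quotient of a bundle of slope $-N$.

The following facts will be used repeatedly. Their twisted forms follow from the untwisted ones by passing to an isogenous cover.
\begin{itemize}
\item[(1)] The property $\IT$ is invariant under pull-back by isogenies. It is preserved by extensions, by exterior tensor products and by adding a nef class. If $\cF\tw N$ and $\cG\tw{N'}$ are $\IT$ and $\cG$ is locally free, then $(\cF\otimes\cG)\tw{N+N'}$ is $\IT$ (\cite[Proposition 3.1]{PP3}, \cite[Proposition 3.4]{C}).
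\item[(2)] An $\IT$ sheaf $\cF$ is a quotient of a sum of elements of $\Pic^0(X)$. Hence twisted $\IT$ sheaves are generated. If moreover $\cG$ is an $\IT$ vector bundle, then the products $H^0(\cF\otimes P)\cdot H^0(\cG\otimes P^{-1})$, with $P\in\Pic^0(X)$, span $H^0(\cF\otimes\cG)$ (\cite[Proposition 2.13 and Theorem 2.5]{PP1}).
\item[(3)] If $\fa$ is a non-zero ideal, $\fa\tw N$ is generated and $N'-N$ is ample, then $\cJ(\fa)\tw{N'}$ is $\IT$. The same holds for $\cJ(F)$ when $F$ is an effective $\mathbb Q$-divisor of class $N$ (Nadel vanishing, \cite[\S9.4]{Laz}).
\item[(4)] If $N$ is ample and $(N^d\cdot B)>(2d)^d$ for all abelian subvarieties $B$ of dimension $d\geq1$, then $\cI_o\tw N$ is $\IT$ (the main theorem of \cite{J}, with \cite[Lemma 3.3]{C}).
\end{itemize}

\begin{lemm}\label{kodaira}
Let $\cL$ be a line bundle on a smooth projective variety $Z$, and let $f_i\colon Z\to A$ be finitely many morphisms. Let $\cF_i$ be vector bundles on $A$ such that, for each $i$, either $\cF_i\tw{-N_i}$ is $\IT$ or $\cF_i$ has slope $N_i$. If $\cL-K_Z+\sum f_i^*N_i$ is ample, then $\cL\otimes\bigotimes f_i^*\cF_i$ has no higher cohomology.
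\end{lemm}
\begin{proof}
After slightly decreasing the $N_i$ of the second kind, all $\cF_i\tw{-N_i}$ are $\IT$. Let $f=(f_i)$. The higher direct images $R^kf_*\cL$ vanish, and Kodaira vanishing on \'etale covers of $Z$ shows that $f_*\cL\tw{\boxtimes N_i}$ is $\IT$. Now tensor with $\boxtimes\cF_i$ and use (1).
\end{proof}

\subsection{Division after Skoda and Ein--Lazarsfeld}
We need twisted forms of two results of \cite{EL2}. A bar denotes integral closure. Recall that $\overline\fa^{\,k}\cdot\cJ(\fc)\subset\cJ(\fa^k\fc)$.

\begin{lemm}\label{division}
Let $H$ be an ample class on an abelian variety of dimension $m$. Let $\cE\to\fa$ be a surjection from a bundle of slope $-H$ onto a non-zero ideal.
\begin{itemize}
\item[(1)] Assume that $\cI_o\tw H$ is generated, and let $\delta\geq(H^m)$ be an integer. Then $V(\fa)$ has at most $\delta$ irreducible components, and $(\sqrt\fa)^\delta\subset\overline\fa$.
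\item[(2)] Let $\fc\neq0$ be an ideal such that $\fc\tw H$ is generated. Let $\cF$ be a vector bundle such that $\cF\tw{-(m+3)H}$ is $\IT$. Then
$$H^0(\cE\otimes\cF\otimes\cJ(\fa^m\fc))\longrightarrow H^0(\cF\otimes\cJ(\fa^{m+1}\fc))$$
is surjective.
\end{itemize}
\end{lemm}
\begin{proof}
(1) Let $F=\sum r_iF_i$ be the divisor defined by $\fa$ on its normalized blow-up, and let $Z_i$ be the image of $F_i$. The class $N=H-F$ is nef, so
$$(H^m)\geq\sum_k(F\cdot H^k\cdot N^{m-1-k})\geq\sum_i r_i\,(H^{\dim Z_i}\cdot Z_i)\geq\sum_i r_i.$$
The last inequality holds because the Seshadri constant of $H$ is at least $1$. Both claims follow.

(2) Let $\mu$ be a log resolution on which $\fa$ and $\fc$ define divisors $F$ and $F'$, and let $K$ be its canonical divisor. The surjection $\mu^*\cE\to\cO(-F)$ gives an exact Koszul complex with terms
$$\mu^*({\textstyle\bigwedge^i}\cE\otimes\cF)\otimes\cO(K-(m+1-i)F-F'),\qquad i\geq0.$$
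For $i\leq m+1$ these have no higher cohomology, by local vanishing and facts (1) and (3). For $i>m+1$ their $H^{i-1}$ vanishes for dimension reasons. So the last map of the complex is surjective on global sections.
\end{proof}

\subsection{Alternating sections}
On $A\times A^n$, with coordinates $(x,y_1,\dots,y_n)$, let $\Sigma_b=\{x=y_b\}$ and $\Sigma=\bigcup\Sigma_b$. Then $\cI_\Sigma=\prod\cI_{\Sigma_b}=\cJ(\cI_\Sigma^g)$. If $L$ is globally generated and $\cF$ is a vector bundle on $A$, then
$$H^0(A,M^{\otimes n}\otimes\cF)=H^0(A\times A^n,\cI_\Sigma\otimes(\cF\boxtimes L^{\boxtimes n})),$$
and $\bigwedge^nM$ corresponds to the sections that are alternating in the $y_b$. For $S\subset\{1,\dots,n\}$, let $\fd_S$ be the product of the ideals $\cI_o[y_a-y_b]$ over all pairs $a<b$ in $S$.

\begin{lemm}\label{pauli}
Given $g$, $j\geq2$ and $\delta\geq1$, there is an integer $n\geq j$ such that every alternating section of $\cI_\Sigma\otimes(\cF\boxtimes L^{\boxtimes n})$ has coefficients in $\mathfrak D^{\delta n}\cdot\cI_\Sigma$, where $\mathfrak D=\sum_{|S|=j}\fd_S$.
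\end{lemm}
\begin{proof}
Put $s=2j\delta$, $K=sj^2$, $m=(2K)^g$ and $n=2jm$.

We first treat polynomials in the variables $u_a=y_a-x\in\mathbb C^g$. It is enough to consider the antisymmetrization of a monomial $u^\alpha=\prod u_a^{\alpha_a}$ whose exponents $\alpha_a\in\mathbb N^g$ are distinct and non-zero. We use induction on $\sum\|\alpha_a\|^2$, where the norm is Euclidean.

By a greedy choice we find $m$ disjoint sets of $j$ indices such that, within each set, the exponents are at mutual distance at least $K$ in the supremum norm. For each pair in one of these sets, choose an ordering $(a,b)$ and a coordinate $i$ with $\alpha_{a,i}-\alpha_{b,i}\geq K$. Multiply $u^\alpha$ by all the factors $(1-u_{b,i}/u_{a,i})^s$. A variable occurring in a denominator does so with total exponent less than $K$. So the result is $\prod(u_{a,i}-u_{b,i})^s$ times a monomial which still involves every $u_a$. It therefore lies in $\mathfrak D^{sm}\cI_\Sigma=\mathfrak D^{\delta n}\cI_\Sigma$, and so does its antisymmetrization.

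Now expand the product. If a term takes $k$ fractions from one of the sets, then $k\leq s\binom j2<K$, and the contribution of that set to $\sum\|\alpha_a\|^2$ drops by at least $2Kk-2k^2$. So the induction applies to all terms other than $u^\alpha$.

Thus, on $\mathbb C^g\times(\mathbb C^g)^n$, the sheaf $\cI_\Sigma/\mathfrak D^{\delta n}\cI_\Sigma$ has no non-zero alternating section. The alternating part of its direct image on the affine quotient by $\mathfrak S_n$ is therefore zero. Hence no completed stalk contains a non-zero element which is alternating under the stabilizer of the point. Finally, lift a point of $A\times A^n$ to the universal cover so that equal coordinates have equal lifts. This identifies the local ideals and the stabilizers, and the lemma follows.
\end{proof}

\subsection{Curves of small degree}
Curves are irreducible and reduced. The next lemma is essentially due to Debarre \cite{Deb}.

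\begin{lemm}\label{debarre}
Let $N$ be an ample class. Let $C$ be a curve through $o$ which generates an abelian subvariety $B$ of dimension $d$. Then $(N\cdot C)\geq d\,\chi(N|_B)^{1/d}$.

If $(N\cdot C)<d\,(2\chi(N|_B))^{1/d}$, then $C$ is smooth of genus $d$ and $B$ is its Jacobian. In this case the eigenvalues of $N|_B$ with respect to the theta class $\Theta$ have sum $(N\cdot C)$ and product $\chi(N|_B)$.
\end{lemm}
\begin{proof}
Let $(J,\Theta)$ be the Jacobian of the normalization of $C$ and let $f\colon J\to B$ be the induced map. Then $\Theta'=\hat f^*\Theta$ is a polarization on $\hat B$. The endomorphism $\varphi_{\Theta'}\varphi_N$ of $T_oB$ has positive eigenvalues, with sum $(N\cdot C)$ and product $\chi(\Theta')\chi(N|_B)$ (see \cite{Deb}). Hence $(N\cdot C)\geq d\,(\chi(\Theta')\chi(N|_B))^{1/d}$. If $\chi(\Theta')=1$, then $(\hat B,\Theta')$ is a factor of $(J,\Theta)$. The latter is indecomposable, so $f$ is an isomorphism.
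\end{proof}

For an ample class $D$ and an abelian subvariety $B$, let $D^B$ be the form $v\mapsto\min_{w\in T_oB}D(v+w)$. It comes from an ample class on $A/B$, which we denote in the same way. Since $\chi$ is the volume of the flat torus, for $B\subset B'$ we have
\begin{equation}\label{fubini}
\chi(D|_{B'})=\chi(D|_B)\cdot\chi(D^B|_{B'/B}).
\end{equation}

\begin{lemm}\label{normalize}
Let $D_0$ be an ample class on $A$ with $\chi(D_0|_B)\geq g^{-\dim B}$ for all $B$. There is an ample class $D\leq D_0$ satisfying the same inequalities, such that $\chi(D)\leq4^g$ and $(D\cdot C)\geq\min\{2,(D_0\cdot C)\}$ for all curves $C$.
\end{lemm}
\begin{proof}
Start with $D=D_0$, and suppose that $\chi(D)>4^g$. Choose $B$, possibly zero, minimizing $4^{-\dim B}\chi(D|_B)$. Then $B\neq A$, and \eqref{fubini} gives $\chi(D^B|_{B''})\geq4^{\dim B''}$ for all $B''\subset A/B$. Put $D'=D-\frac12D^B$, so that $D'|_B=D|_B$ and $D'\geq\frac12D^B$.

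Curves contracted in $A/B$ keep their degree. All other curves have $D'$-degree at least $2$, by Lemma \ref{debarre}. For an abelian subvariety $B'$, put $B_0=(B\cap B')^0$. Then \eqref{fubini} gives $\chi(D'|_{B'})\geq\chi(D|_{B_0})\,2^{\dim B'/B_0}\geq g^{-\dim B'}$. So we may replace $D$ by $D'$. Since $\chi(D')\leq\chi(D)/2$, the process stops.
\end{proof}

From now on we assume \eqref{hyp}. We also assume $g\geq2$, since the case of elliptic curves is covered by \cite{G}. A quantity is \emph{bounded} if it is bounded in terms of $g$ alone. We take $p$ larger than the finitely many bounded quantities that occur below. This defines $p_0(g)$.

Fix the class $D$ obtained from $D_0=L/p$ by Lemma \ref{normalize}. By Lemma \ref{debarre}, every curve has $D$-degree greater than $1$. Call a curve $C$ through $o$ \emph{short} if $(D\cdot C)<2^{1/g}$. For such a curve $(L\cdot C)=p(D\cdot C)$. By Lemma \ref{debarre} it is smooth, of genus $d$ say, and it generates its Jacobian $(B,\Theta)$. By Torelli's theorem there are at most countably many short curves up to translation. Put $D_C=D/(D\cdot C)$ and $\kappa=(2g)^{-g}$. Lemma \ref{debarre} gives
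\begin{equation}\label{short}
L\geq(p+3d)D_C,\qquad D_C|_B\geq\kappa\Theta,\qquad D_C|_B\leq(1-\kappa)\Theta\ \text{ if }d\geq2 .
\end{equation}
For the last two inequalities, note that the eigenvalues of $D_C|_B$ have sum $1$ and product at least $\kappa$.

\begin{lemm}\label{constant}
There is a bounded integer $c\geq1$ with the following properties. Let $Z$ be the origin, a short curve, or the Jacobian of a short curve.
\begin{itemize}
\item[(1)] The sheaves $\cI_Z\tw{cD}$ and $\cI_Z[y-x]\tw{cD[x]+cD[y]}$ are $\IT$.
\item[(2)] Let $\cF$ be a vector bundle with $\cF\tw{-cD}$ $\IT$. Then the spaces $H^0(\cI_{x+Z}\otimes\cF)$, $x\in A$, form a vector bundle $\cK_Z(\cF)$, and $\cK_Z(\cF)\tw{cD}$ is $\IT$.
\end{itemize}
\end{lemm}
\begin{proof}
Consider the first sheaf in (1). For $Z=\{o\}$ apply fact (4). For the Jacobian $B$ of a short curve $C$ we have $\chi(D|_B)\leq2$. So by \eqref{fubini}, fact (4) applies to a bounded multiple of $D^B$ on $A/B$. Pulling back to $B\times B^\perp$, where $B^\perp$ is the $D$-orthogonal complement, gives the claim for $\cI_B$. Smooth curves of genus at most $g$ form a bounded family, so $\cI_{C/B}$ is $\IT$ after a bounded twist by $\Theta$. With \eqref{short} this gives the claim for $\cI_C$.

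After tripling $c$, the claim on the second sheaf follows from \eqref{CS}. Part (2) follows from (1) by pushing forward to the factor $x$.
\end{proof}

In particular $L$ is globally generated, $M=\cK_o(L)$, and $M\tw{cD}$ is $\IT$.

\section{The main result}

Fix a rational number $\eta>0$, depending only on $g$, such that $\eta\leq\frac1{16c}$ and $1-4\eta\geq2^{-1/g}$. Fix an integer $K\geq2$ with $\frac{K+g}{K-1}(1-4\eta)\leq1-3\eta$. Then fix a bounded integer $j$ so large that, with $r=c(\lceil\sqrt{2j}\,\rceil+g)$,
\begin{equation}\label{j}
c\leq\eta j\qquad\text{and}\qquad\frac{K+g}{K-1}\big((g+K)r+1\big)<\eta j .
\end{equation}
For $0\leq n\leq p+1$ put
$$t_n=1-(1-\eta)\frac{p+1-n}{p}.$$

\begin{theo}\label{wedge}
The twisted bundle $\bigwedge^nM\tw{t_nL}$ is $\IT$ for $0\leq n\leq p+1$.
\end{theo}

Since $t_n\leq1$, this gives $H^1(\bigwedge^nM\otimes L^k)=0$ for $n\leq p+1$ and $k\geq1$. Theorem \ref{main} then follows from the usual criterion \cite[\S1]{EL1}.

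We prove Theorem \ref{wedge} by induction on $n$. As $t_nL\geq\frac{\eta p}2D$ and $M\tw{cD}$ is $\IT$, it holds for bounded $n$. So we may assume that $n$, like $p$, exceeds the bounded quantities occurring below. Fix a bundle $\cN$ of slope $t_nL$. By induction,
\begin{equation}\label{ind}
({\textstyle\bigwedge^{n-i}}M\otimes\cN)\tw{-(1-\eta)iD}\ \text{ is $\IT$ for }1\leq i\leq n .
\end{equation}
We may assume $(1-\eta)(p+3g)\leq p$. Then for a short curve $C$ of genus $d$, \eqref{short} gives
\begin{equation}\label{margin}
t_nL\geq(n+3d-1)D_C .
\end{equation}

We now set up an interpolation problem for $\cX=\bigwedge^{n-j}M\otimes\cN$. Let $Y=A^j$, $H=\sum D[y_b]$ and $\fd=\fd_{\{1,\dots,j\}}$. Let $\pi\colon Y'=A^j\to Y$ be multiplication by an integer such that $\pi^*H$ is integral. We keep the notation $y_b$, $\Sigma_b$ and $\Sigma$ after base change to $Y'$.

A \emph{form of degree $\lambda$} is a section of a line bundle of class $\lambda\pi^*H$ on $Y'$. A line bundle $\cP$ on $Y'$ is \emph{admissible} if its class is $\pi^*(L^{\boxtimes j}-\mu H)$ for an integer $\mu\leq p/2$. For such $\cP$, let $Q(\cP)$ be the cokernel of restriction to the $\Sigma_b$:
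$$\ev\colon H^0(A\times Y',\cX\boxtimes\cP)\longrightarrow\bigoplus_{b=1}^jH^0(Y',\cX[y_b]\otimes\cP).$$
Since $\cO_\Sigma\subset\bigoplus\cO_{\Sigma_b}$ and $H^1(\cX\boxtimes\cP)=0$, there is a natural inclusion
\begin{equation}\label{incl}
H^1(A\times Y',\cI_\Sigma\otimes(\cX\boxtimes\cP))\subset Q(\cP).
\end{equation}
A form $h\in H^0(\cH)$ is \emph{null} if multiplication $h\colon Q(\cP)\to Q(\cP\otimes\cH)$ is zero for every admissible $\cP$. Sums and multiples of null forms are null, and so are their translates under $\ker\pi$.

\begin{prop}\label{null}
There is a bounded integer $u$ such that $h^u$ is null for every form $h$ of degree $cj^2$ lying in $\pi^*\fd$.
\end{prop}

For a short curve $C$ and $S\subset\{1,\dots,j\}$ with $|S|>(1-4\eta)j$, put
$$V_{C,S}=\{y\in Y\mid\text{the points $y_b$, $b\in S$, lie on one translate of }C\}.$$
We first work away from these subvarieties, and then on them.

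\subsection{When the points do not gather on a short curve}

\begin{lemm}\label{spread}
There is a bounded integer $\lambda\geq c$ such that the null forms of degree $\lambda$ have no common zero outside the preimage of $V(\fd)\cup\bigcup V_{C,S}$.
\end{lemm}
\begin{proof}
Fix a point $v'\in Y'$ outside this preimage, and write $v=\pi(v')$. The set $Z=\{v_1,\dots,v_j\}$ has $j$ elements, and every curve $C$ satisfies
$$|Z\cap C|\leq(1-4\eta)j\,(D\cdot C).$$
For translates of short curves this is the assumption. For other curves it follows from $(1-4\eta)2^{1/g}\geq1$.

\emph{Step 1: multiplicities of curves along $Z$.} Let $\fb\subset\cI_Z$ be the sum of the images of all maps from bundles of slope $-rD$ to $\cI_Z$. We claim that $\dim V(\fb)\leq1$. Put $k=\lceil\sqrt{2j}\,\rceil$. Since $\cI_x^k=\cJ(\cI_x^{k+g-1})$, fact (3) shows that $\cI_x^k\tw{rD}$ is $\IT$ for every $x$. So a surface imposes at least $\binom{k+1}2\operatorname{rk}\cE>j\operatorname{rk}\cE$ conditions on the sections of a bundle $\cE$ of slope $rD$. The set $Z$ imposes at most $j\operatorname{rk}\cE$ conditions, and the claim follows.

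If $C\not\subset V(\fb)$, then $\sum\mult_{v_b}C\leq r(D\cdot C)$, because $\fb\tw{rD}$ is generated. If $C\subset V(\fb)$, then $\cO_C$ is a quotient of the one-dimensional sheaf $\cO_A/\cJ(\fb^g)$. By fact (3), $\cO_C\tw{tD}$ is then $\IT$ for $t>gr$, so that $\chi(\cO_C)\geq-gr(D\cdot C)$. The normalization $\widetilde C$ is not rational, hence
$$\sum_{x\in C}(\mult_xC-1)\leq\chi(\cO_{\widetilde C})-\chi(\cO_C)\leq gr(D\cdot C).$$

Choose a linear form $\ell$ on $T_oA$ which is non-zero on the tangent line of every branch, at a point of $Z$, of the finitely many curves in $V(\fb)$. Using the exponential map, define the $\cI_o$-primary ideal $\fq=(\ell)+\cI_o^K$. Its log canonical threshold is $1+(g-1)/K$. Let $\fq_a$ be its translate to $v_a$. On a curve $C\subset V(\fb)$ the ideal $\fq_a$ vanishes to order $\mult_{v_a}C$. On any other curve it vanishes to order at most $K\mult_{v_a}C$. Therefore $\prod\fq_a$ defines on every $\widetilde C$ a divisor of degree at most $t(D\cdot C)$, where
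$$t=(1-4\eta)j+(g+K)r .$$

\emph{Step 2: an interpolation determinant.} Fix an index $b$ and put $\fq'=\cI_{v_b}\cdot\prod_{a\neq b}\fq_a^K$. Let $E$ be the exceptional divisor of the blow-up of $\fq'$. By Step 1, $KtD-E$ is nef, so $K(t+1)D-E$ is ample. Take $q$ large and divisible, and let $\cL$ be a line bundle of class $qK(t+1)D$. Then $H^0(\cL)\to\cL/\fq'^q\cL$ is surjective.

Let $\xi_0$ and $\xi$ be the subschemes defined by $\cI_o^q$ and $\fq^{Kq}$, of lengths $l_0$ and $l$. The ratio $l/l_0$ is bounded. On $A\times Y$ consider the map of vector bundles
$$H^0(\cL)\longrightarrow H^0(\cL|_{x+\xi_0})\oplus\bigoplus_{a\neq b}H^0(\cL|_{y_a+\xi}).$$
It is surjective at $(v_b,v)$. Let $\Phi$ be a maximal minor not vanishing there. Its divisor has class $l_0\cL[x]+l\sum_{a\neq b}\cL[y_a]$.

We claim that $\Phi\in\fq[x-y_a]^{(K-1)ql_0}$ at a general point of $\Sigma_a$, for $a\neq b$. Near such a point, choose a frame of $H^0(\cL)\otimes\cO$, depending only on $y_a$, in which all but $l$ members vanish on $y_a+\xi$. In any non-zero term of a maximal minor, the rows belonging to $y_a+\xi$ use up these $l$ members. So each of the $l_0$ entries taken from the rows of $x+\xi_0$ is a derivative of order less than $q$ of a function in $\fq[x-y_a]^{Kq}$. This proves the claim.

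Put $F=\frac{K+g}{K(K-1)ql_0}\operatorname{div}\Phi$. The ideal $\cJ(F)$ is contained in $\cI_{\Sigma_a}$ for all $a\neq b$, and it is trivial at $(v_b,v)$. The coefficient of $D[x]$ in the class of $F$ is $\frac{K+g}{K-1}(t+1)$, which is less than $(1-2\eta)j$ by \eqref{j}. The coefficients of the $D[y_a]$ are bounded. Facts (2) and (3) now give a section
$$f\in H^0(A\times Y',\cE\boxtimes\cH)$$
which vanishes on $\Sigma_a$ for all $a\neq b$, but not at $(v_b,v')$. Here $\cE$ has slope $(1-2\eta)jD$, and the class of $\cH$ is a bounded multiple of $\pi^*H$.

\emph{Step 3: a null form.} Choose a map $\phi\colon\cE[y_b]\to\cH'$, with $\cH'$ again a bounded multiple of $\pi^*H$, such that the form $h_b=\phi(f|_{\Sigma_b})$ does not vanish at $v'$. Let $\sigma\in H^0(\cX[y_b]\otimes\cP)$ with $\cP$ admissible. By \eqref{ind} and \eqref{j}, $(\cX\otimes\cE^\vee)\tw{-cD}$ is $\IT$. So by Lemma \ref{constant}(1), $\sigma\otimes\phi$ extends from $\Sigma_b$ to a section of $(\cX\otimes\cE^\vee)\boxtimes(\cP\otimes\cH')$. Contracting with $f$, we get a section which restricts to $h_b\sigma$ on $\Sigma_b$ and to zero on the other $\Sigma_a$. Hence $h_1\cdots h_j$ is null. It has bounded degree and does not vanish at $v'$.
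\end{proof}

\subsection{When the points gather on a short curve}
Fix $V=V_{C,S}$, where $C$ has genus $d$ and Jacobian $(B,\Theta)$. Put $A'=A$ if $d\geq2$, and $A'=B^\perp$ if $d=1$. Let $U=A'\times C^S$, with coordinates $a$ and $w_b$ for $b\in S$. Setting $y_b=a+w_b$ for $b\in S$ defines a surjection
$$\nu\colon U\times A^{j-|S|}\longrightarrow V .$$
For $d=1$ it is an isogeny of abelian varieties.

\begin{lemm}\label{conductor}
For every sufficiently large bounded integer $s$, the sheaf $\cI_V\tw{sH}$ is $\IT$, and if $d\geq2$ then $\fd^s\cdot\nu_*\cO\subset\cO_V$.
\end{lemm}
\begin{proof}
Fix $b_0\in S$, and use $y_b-y_{b_0}$ as a coordinate in place of $y_b$ for the other $b\in S$. Then $V$ is the product of a power of $A$ with the image $V_0\subset B^{|S|-1}$ of $C^S$.

Suppose $d\geq2$. Then $\nu$ is the product of $C^S\to V_0$ with an identity map. Two distinct translates of $C$ share at most two points, and the fibres of the canonical map have at most two points. As $|S|\geq3$, the map $C^S\to V_0$ is an isomorphism over the configurations of distinct points. So a power of $\fd_S$ annihilates $\nu_*\cO/\cO_V$.

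The map $C^S\to B^{|S|-1}$ depends only on $|S|$ and on the curve $C$, which varies in a bounded family. By generic flatness and Noetherian induction, the power above is bounded. For the same reason, for any $d$, the ideal of $V_0$ in $B^{|S|-1}$ is $\IT$ after twisting by a bounded multiple of $\Theta^{\boxtimes(|S|-1)}$. We conclude by \eqref{short} and by Lemma \ref{constant}(1) for $Z=B$.
\end{proof}

Let $\omega$ be the class of a point of $C$ and let $\Delta\subset C\times C$ be the diagonal. We have $D_C|_C=\omega$ and $\Theta|_C=d\omega$. We use the classical identities
\begin{align}
\Delta[z,w]&=\Theta[z-w]-(d-1)(\omega[z]+\omega[w]),\label{diag}\\
\sum_{0\leq l<l'\leq k}\Delta[z_l,z_{l'}]&=(k+d)\sum_{l=0}^k\omega[z_l]-\Theta[z_0+\dots+z_k].\label{diags}
\end{align}
The second follows from the first because $\Theta$ is a quadratic form. By \eqref{CS} and \eqref{diag},
\begin{equation}\label{diagbound}
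\Delta[z,w]\leq(1+d\epsilon)\,\omega[z]+(1+d/\epsilon)\,\omega[w].
\end{equation}

Let $\cP$ be admissible. Then $\pi_*\cP=\boxtimes_b\cP_b$, where each $\cP_b$ has slope $L-\mu D\geq\frac p2D$. For a bounded integer $s$, consider on $U$ the divisor $\Delta_S=\sum_{b<b'}\Delta[w_b,w_{b'}]$, and the bundle and class
$$\cR=\bigotimes_{b\in S}\cP_b[a+w_b]\otimes\cO(-s\Delta_S),\qquad R=\sum_{b\in S}(L-\mu D)[a+w_b]-s\Delta_S .$$
Since $p$ is large,
\begin{equation}\label{R}
R\geq\frac s5\Big(D[a]+\sum_{b\in S}\omega[w_b]\Big).
\end{equation}
For $d=1$ this follows from \eqref{diagbound} and $D[a+w]=D[a]+D[w]$. For $d\geq2$, \eqref{diag} and \eqref{short} give
$$-\Delta[w,w']\geq\omega[w]+\omega[w']-2\kappa^{-1}(D[a+w]+D[a+w']),$$
and we combine this with $D[a]\leq2D[a+w]+4\omega[w]$.

The next lemma is where the constant $3$ in \eqref{hyp} is used.

\begin{lemm}\label{curve}
Let $\cI$ be the ideal of $\bigcup_{b\in S}\{x=a+w_b\}$ in $A\times U$, and put $\cX_0=\cX\otimes\bigotimes_{b\notin S}\cK_o(\cP_b)$. If the bounded integer $s$ is sufficiently large, then $H^1(A\times U,\cI\otimes(\cX_0\boxtimes\cR))=0$.
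\end{lemm}
\begin{proof}
We write $O(1)$ for bounded quantities that do not depend on $s$. Put
$$\cX_i={\textstyle\bigwedge^{n-j-i}}M\otimes\cN\otimes\bigotimes_{b\notin S}\cK_o(\cP_b).$$
Fewer than $4\eta j$ indices lie outside $S$, and $(1-\eta)j-4\eta cj\geq c$. So by \eqref{ind} and Lemma \ref{constant}, $\cX_i\tw{-(c+i/2)D}$ is $\IT$.

Let $\cC=\{x\in a+C\}\subset A\times U$. We identify $\cC$ with $C\times U$ by writing $x=a+z_0$. There is an exact sequence
$$0\to\cI_{\cC}\to\cI\to\cO_{\cC}\Big(-\sum_{b\in S}\Delta[z_0,w_b]\Big)\to0 .$$
The sheaf $\cI_{\cC}\otimes(\cX_0\boxtimes\cR)$ has the same cohomology as the bundle $\cK_C(\cX_0)[a]\otimes\cR$ on $U$. This bundle has no higher cohomology by Lemma \ref{kodaira}, because $R-cD[a]-K_U$ is ample by \eqref{R}.

Put $\cK=\cK_C(L)[a]$, and define on $\cC$
$$\cG_i=\cK^{\otimes i}\otimes\cX_i[a+z_0]\otimes\cR\otimes\cO\Big(-\sum_{b\in S}\Delta[z_0,w_b]\Big).$$
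It remains to show that $H^1(\cG_0)=0$. Let $i_0=8g(j+1)$. We prove by descending induction that $\cG_i$ has no higher cohomology for $i\leq i_0+\dim\cC$.

Suppose first that $i\geq i_0$. By Lemma \ref{kodaira} it suffices that
$$\tfrac i2D[a+z_0]-ciD[a]+R-\sum_{b\in S}\Delta[z_0,w_b]-K_{\cC}$$
be ample. This follows from $D[a+z_0]\geq\frac12\omega[z_0]-D[a]$, from \eqref{diagbound} with $\epsilon=1$, and from \eqref{R} with $s$ large.

Now let $i<i_0$ and put $k=n-j-i$. There is an exact sequence
$$0\to\cK\to M[a+z_0]\to M_{\cC}\to0,$$
where $M_{\cC}$ has fibre $H^0(C,L[a+z]\otimes\cO(-z_0))$ and $z$ is the variable on $C$. It gives an exact complex
$$\cdots\to\operatorname{Sym}^2\cK\otimes{\textstyle\bigwedge^{k-2}}M\to\cK\otimes{\textstyle\bigwedge^{k-1}}M\to{\textstyle\bigwedge^k}M\to{\textstyle\bigwedge^k}M_{\cC}\to0$$
on $\cC$. By the descending induction, we may therefore replace $\bigwedge^kM$ by $\bigwedge^kM_{\cC}$ in $\cG_i$. In the same way, for $b\notin S$, the bundle $\cK_o(\cP_b)[a+z_0]$ contains $\cK_C(\cP_b)[a]$. The quotient is the direct image of $\cP_b[a+w_b]\otimes\cO(-\Delta[z_0,w_b])$ from an extra factor $C$ with coordinate $w_b$. None of these direct images is accompanied by higher ones.

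So it suffices to treat, for each $S'$ with $S\subset S'\subset\{1,\dots,j\}$, the following bundle on $A'\times C^{S'}\times C^{k+1}$:
\begin{multline*}
\cK^{\otimes i}\otimes\bigotimes_{b\notin S'}\cK_C(\cP_b)[a]\otimes\cR\otimes\bigotimes_{b\in S'\setminus S}\cP_b[a+w_b]\otimes\cN[a+z_0]\\
\otimes\bigotimes_{l=1}^kL[a+z_l]\otimes\cO\Big(-\sum_{b\in S'}\Delta[z_0,w_b]-\sum_{0\leq l<l'\leq k}\Delta[z_l,z_{l'}]\Big).
\end{multline*}
Indeed, the cohomology we need is the part of its cohomology that is alternating in $z_1,\dots,z_k$. Subtracting the diagonals with $1\leq l<l'$ does not change this part, since alternating local sections vanish on them.

Put $q=k+3d-2$ and $z=z_0+\dots+z_k$. By Lemma \ref{kodaira} and \eqref{diags}, it is enough to show that $\Xi_1+\Xi_2$ is ample, where
\begin{align*}
\Xi_1&=t_nL[a+z_0]+\sum_{l=1}^kL[a+z_l]+\Theta[z]-q\sum_{l=0}^k\omega[z_l],\\
\Xi_2&=R+\frac p2\sum_{b\in S'\setminus S}D[a+w_b]-c(i+j)D[a]\\
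&\qquad-\sum_{b\in S'}\big(\Delta[z_0,w_b]+(2d-2)\omega[w_b]\big).
\end{align*}
By \eqref{margin} we have $L\geq t_nL\geq(q+j+1)D_C$. Since $\omega[z_l]=D_C[z_l]$, we get
$$\Xi_1\geq(j+1)\sum_{l=0}^kD_C[a+z_l]+\Psi,$$
where $\Psi$ is the pull-back of the Hermitian form
$$q(k+1)D_C(a,a)+2q\operatorname{Re}D_C(a,z)+\Theta(z,z)$$
on $A'\times B$. This form is semipositive. For $d=1$ the middle term vanishes. For $d\geq2$ we use $D_C|_B\leq(1-\kappa)\Theta$ and the inequality $k+1\geq(1-\kappa)q$, which holds because $n$ is large.

By \eqref{CS},
$$(j+1)D_C[a+z_0]\geq(j+\tfrac12)\,\omega[z_0]-O(1)D[a].$$
To estimate $\Xi_2$, use \eqref{diagbound} with $\epsilon=\frac1{4dj}$ and \eqref{R}. For $b\in S'\setminus S$, use a bounded multiple of the inequality $D[a+w_b]\geq\frac12\omega[w_b]-D[a]$. For $s$ large we obtain
$$\Xi_2\geq-(j+\tfrac14)\,\omega[z_0]+\sum_{b\in S'}\omega[w_b]+\big(\tfrac s5-O(1)\big)D[a].$$
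Hence
$$\Xi_1+\Xi_2\geq D[a]+\tfrac14\omega[z_0]+\sum_{b\in S'}\omega[w_b]+\sum_{l=1}^kD_C[a+z_l],$$
which is ample.
\end{proof}

Fix a bounded $s$ for which Lemmas \ref{conductor} and \ref{curve} hold for all $C$ and $S$.

\begin{lemm}\label{gather}
Let $h$ be a form of degree $cj^2$ in $\pi^*\fd$, and let $\cP$ be admissible. Every element of $h^{2s+1}Q(\cP)$ is a sum of products $f\cdot\sigma'$, where $f$ is a form in $\pi^*\cI_V$ and $\sigma'\in Q(\cP')$ for some admissible $\cP'$.
\end{lemm}
\begin{proof}
Let $h\in H^0(\cH)$ and let $\sigma=(\sigma_b)$ be in the target of $\ev$. We push forward by $\pi$ and work on $Y$.

Apply Lemma \ref{curve} to $\cP\otimes\cH^{s+1}$. By the definition of the bundles $\cK_o(\cP_b)$, it shows that every section of
$$\cX\boxtimes\big(\nu^*\pi_*(\cP\otimes\cH^{s+1})\otimes\cO(-s\Delta_S)\big)$$
over the union of the $j$ graphs $\{x=y_b\}$ extends to $A\times U\times A^{j-|S|}$. Since $\fd\cdot\bigoplus\cO_{\Sigma_b}\subset\cO_\Sigma$, the tuple $\nu^*(h^{s+1}\sigma)$ is such a section. Choose an extension of it.

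Multiply this extension by $h^s$, and if $d=1$ take its normalized trace under $\nu$. By Lemma \ref{conductor} the result is a section on $A\times V$, and it lifts to $A\times Y$. Therefore $h^{2s+1}\sigma$ is congruent, modulo the image of $\ev$, to a tuple vanishing on $\pi^{-1}(V)$. Now apply fact (2) to the $\IT$ sheaves $\pi^*\cI_V\otimes\cH^{2s+1}$ and $\cX[y_b]\otimes\cP$.
\end{proof}

\subsection{The proof of Proposition \ref{null}}
Let $\lambda$ be as in Lemma \ref{spread}. The null forms of degree $\lambda$ generate an ideal $\pi^*\fa\neq0$, and $\fa\tw{\lambda H}$ is generated. The volume of $\lambda H$ is bounded, because $\chi(D)\leq4^g$. By Lemma \ref{division}(1), $V(\fa)$ has a bounded number of components. Each of them lies in $V(\fd)$ or in one of the countably many $V_{C,S}$. So
$$V(\fa)\subset V(\fd)\cup V_1\cup\dots\cup V_e,$$
where $e$ is bounded and each $V_i$ is some $V_{C,S}$.

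By Lemma \ref{division}(1) on $Y$ and Lemma \ref{division}(2) on $Y'$, there is a bounded $m$ with the following property. Every form of degree at least $m$ lying in $\pi^*(\fd\,\cI_{V_1}\cdots\cI_{V_e})^m$ is a sum of multiples of null forms, and so is null.

Apply Lemma \ref{gather} $m$ times for each $V_i$. Every element of $h^{(2s+1)em}Q(\cP)$ is then a sum of products $f\cdot\sigma'$ with $f\in\pi^*(\cI_{V_1}\cdots\cI_{V_e})^m$. Each $h^mf$ is null. So we may take $u=(2s+1)em+m$. \qed

\subsection{The proof of Theorem \ref{wedge}}
Put $W=H^0(L)$ and consider the exact sequences
\begin{equation}\label{koszul}
0\to{\textstyle\bigwedge^k}M\to{\textstyle\bigwedge^k}W\otimes\cO_A\to{\textstyle\bigwedge^{k-1}}M\otimes L\to0 .
\end{equation}
With \eqref{ind}, the case $k=n$ gives $H^i(\bigwedge^nM\otimes\cN)=0$ for $i\geq2$. For $i=1$ we must show that every section $F$ of $\bigwedge^{n-1}M\otimes L\otimes\cN$ lifts to $\bigwedge^nW\otimes\cN$.

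By Lemma \ref{constant}(1) and fact (2), $\pi^*\fd$ is generated by finitely many forms $h_i\in H^0(\cH_i)$ of degree $cj^2$. Multiplication by the $h_i^u$, followed by the trace, gives a map
$$\cE=\bigoplus_i\pi_*\cH_i^{-u}\longrightarrow\cO_Y.$$
The integral closure of its image contains $\fd^u$.

Let $n_0$ be the bounded integer given by Lemma \ref{pauli} for $\delta=3gu$. We may assume $n>n_0$. View $F$ as an alternating section of $\cI_\Sigma\otimes\cF$ on $A\times A^{n_0}$, where
$$\cF=({\textstyle\bigwedge^{n-1-n_0}}M\otimes\cN\otimes L)\boxtimes L^{\boxtimes n_0}.$$
For each $S\subset\{1,\dots,n_0\}$ with $|S|=j$, let $\cE_S\to\cO$ be the pull-back of $\cE\to\cO_Y$ under the corresponding projection. Let $\mathfrak N$ be the sum of their images. Then $\mathfrak D^u\subset\overline{\mathfrak N}$. The dimension $m=g(n_0+1)$ satisfies $m+1\leq3gn_0$. So by Lemma \ref{pauli} the coefficients of $F$ lie in
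$$\overline{\mathfrak N}^{\,m+1}\cdot\cJ(\cI_\Sigma^g)\subset\cJ(\mathfrak N^{m+1}\cI_\Sigma^g).$$

Take a bounded multiple $H'$ of $D^{\boxtimes(n_0+1)}$ such that $\cI_\Sigma^g\tw{H'}$ and all $\cE_S\tw{H'}$ are generated. By \eqref{ind} and $L\geq pD$, the twisted bundle $\cF\tw{-(m+3)H'}$ is $\IT$. By Lemma \ref{division}(2), $F$ is a sum of images of sections of the sheaves $\cE_S\otimes\cI_\Sigma\otimes\cF$.

In the term belonging to $S$, antisymmetrize the $n-1-j$ tensor factors outside $S$. This writes $F$ as a sum of images, under the wedge product, of sections
$$\operatorname{Tr}(h_i^uG)\in H^0(A,M^{\otimes j}\otimes{\textstyle\bigwedge^{n-1-j}}M\otimes L\otimes\cN).$$
Here $G$ is a section of $\cI_\Sigma\otimes\big((\bigwedge^{n-1-j}M\otimes L\otimes\cN)\boxtimes\cP\big)$ on $A\times Y'$, and $\cP=\pi^*L^{\boxtimes j}\otimes\cH_i^{-u}$ is admissible.

The connecting map of \eqref{koszul} for $k=n-j$ sends $G$ to a class in $H^1(\cI_\Sigma\otimes(\cX\boxtimes\cP))$. By \eqref{incl} and Proposition \ref{null}, this class is killed by $h_i^u$. So $\operatorname{Tr}(h_i^uG)$ lifts to $M^{\otimes j}\otimes\bigwedge^{n-j}W\otimes\cN$. Up to sign, the wedge product with $M^{\otimes j}$ commutes with the surjections in \eqref{koszul}. Hence $F$ lifts to $\bigwedge^nW\otimes\cN$.

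This completes the proofs of Theorems \ref{wedge} and \ref{main}. \qed

\subsection{Optimality and the proof of Corollary \ref{cor}}\label{sharp}
Suppose that $L$ satisfies $(N_p)$ with $p\geq1$. Then any $p+2$ distinct points of $A$ are linearly independent. Indeed, let $\Lambda$ be a linear space of least dimension containing a dependent set of points of $A$. A curve in $A$ is not rational, so its general hyperplane section is dependent. Hence $A\cap\Lambda$ is finite. If $\dim\Lambda\leq p$, then $A\cap\Lambda$ has length at most $\dim\Lambda+1$ by \cite[Theorem 1.1]{EGHP}, a contradiction.

In particular $(N_p)$ excludes elliptic curves of degree at most $p+2$. This proves part (3) of Corollary \ref{cor}. For part (1), take $c_g=p_0(g)+3$ and apply Theorem \ref{main} with $\max\{p,p_0(g)\}$. Part (2) holds because $d!/d^d\leq\frac12$ for $d\geq2$.

Finally, let $(J,\Theta)$ be the Jacobian of a curve $C$ of genus $d\geq1$, and assume that $J$ is simple. For $m\geq4$ put $L=m\Theta$ and $p=d(m-2)$, so that
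$$h^0(L)=\Big(2+\frac pd\Big)^d .$$
The line bundle $L|_C\otimes K_C^{-1}$ has degree $p+2\geq2d$, so it has a reduced divisor. As in \cite{GL}, the $p+2$ points of this divisor are dependent, and $(N_p)$ fails. For $g>d$, take the product of $(J,L)$ with a simple abelian variety not isogenous to $J$, carrying a sufficiently positive polarization. Then \eqref{hyp} holds for every $B\neq J$, and $(N_p)$ still fails. Since $m$ is arbitrary, the constant $3$ in \eqref{hyp} cannot be lowered to $2$ in any dimension $d$.

\end{document}
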